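# Steinberg deformation rings and the nilpotent commuting variety are Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Steinberg deformation rings for $GL_n$ over a $p$-adic field are normal and Cohen–Macaulay, for every $n$ and every odd coefficient prime $\ell\ne p$. We also prove that the variety of pairs of commuting nilpotent matrices is Cohen–Macaulay in every characteristic other than $2$, and we find its ideal when $n!\neq0$. In every characteristic, we prove that the isospectral commuting variety of $\mathfrak{gl}_n$ is normal and Gorenstein.

## 1. Introduction

Vilonen and Xue [VX] studied the null-cone $G\cdot\mathfrak n^{\oplus r}$ in order to extend Snowden's Cohen–Macaulayness results for two-dimensional ordinary Galois deformation rings [Sn]. Snowden's method needs two facts about the resolution by flags: it has no higher cohomology, and its functions come from the ambient vector space. Vilonen and Xue proved both for $\mathfrak{sl}_3$ and showed that both fail in higher rank.

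Funck and Shotton [FS] carried the method over to Steinberg deformation rings, the analogue for $\ell\neq p$, again in dimension at most three. There the matrices satisfy a commutation relation. We show that once this relation is imposed, both facts hold in every rank.

Let $\Lambda$ be a field or a discrete valuation ring. Let $f(T)=qT+(\text{higher terms})\in\Lambda[T]$, with $q\in\Lambda^\times$. Define $\mathfrak X_f\subset (GL_n\times\mathfrak{gl}_n)_\Lambda$ to be the reduced closure of the set of pairs $(g,x)$, over an algebraic closure of $\operatorname{Frac}\Lambda$, such that
$$x\text{ is regular nilpotent},\qquad gxg^{-1}=f(x),\qquad g\text{ acts trivially on }\operatorname{coker}x .$$

**Theorem A.** *If $2\in\Lambda^\times$, then $\mathfrak X_f$ is Cohen–Macaulay and flat over $\Lambda$. Its geometric fibres are integral and Cohen–Macaulay, of dimension $n^2-1$.*

Now let $q$ be the order of the residue field of a $p$-adic field, let $\Lambda$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ with $\ell\ne p$, and take $f=(1+T)^q-1$. Then $\Sigma=1+x$ satisfies the tame relation $g\Sigma g^{-1}=\Sigma^q$, and $\mathfrak X_f$ is the Steinberg component of the space of Langlands parameters, with the unramified twist fixed. Its completed local rings at closed points of the special fibre are the framed *Steinberg deformation rings*.

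**Corollary B.** *For all $n$ and $q$ and all odd $\ell$, the Steinberg deformation rings are normal Cohen–Macaulay domains of dimension $n^2$, flat over $\Lambda$, with reduced special fibre.*

Let $k$ be an algebraically closed field.

**Theorem C.** *If $\operatorname{char}k\ne2$, the variety $\mathcal C_n^{\rm nil}$ of pairs of commuting nilpotent $n\times n$ matrices is Cohen–Macaulay. If $n!\ne0$ in $k$, its ideal is generated by the entries of $xy-yx$ and the traces $\operatorname{tr}(x^ay^b)$ with $a+b\ge1$.*

Consequently the reduced punctual Quot schemes of $\mathcal O_{\mathbb A^2}^{\oplus r}$ are Cohen–Macaulay when $\operatorname{char}k\ne 2$, since they are free quotients of open subsets of $\mathcal C_n^{\rm nil}\times(k^n)^r$.

The *isospectral commuting variety* $\mathcal I_n\subset\mathfrak{gl}_n^2\times(\mathbb A^2)^n$ is the reduced variety of commuting pairs together with an ordering of their joint eigenvalues.

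**Theorem D.** *In every characteristic, $\mathcal I_n$ is normal and Gorenstein.*

### Previous results

* The Cohen–Macaulay property in Corollary B was known for $n=2$ (Shotton [Sh]), and for $n=3$, $\ell>3$, $q\equiv1\pmod\ell$ (Funck–Shotton [FS]). For banal $\ell$ the component is smooth (Funck [Fu]).
* The variety $\mathcal C^{\rm nil}_n$ was known to be Cohen–Macaulay for $n\le3$ ([Sn], [Ng], [FS]). Haiman [H1] proved this property for the punctual Hilbert scheme, the case $r=1$ above. The normality found in [FS] does not persist: for $n=4$ the ideals $(x^2-ay,\,y^2-bx)$ with $ab=0$ give a transverse node.
* Haiman [H2] conjectured that $\mathcal I_n$ is Gorenstein. Ginzburg [Gi] proved this for its normalization, in characteristic zero.
* Sempliner and Yang [SY] recently proved that the full commuting scheme is normal and Cohen–Macaulay; for $\mathfrak{gl}_n$ they assume $n!\ne0$. This does not give Theorem C, because $\mathcal C_n^{\rm nil}$ is a fibre of excess dimension of the map from that scheme to $\operatorname{Sym}^n\mathbb A^2$.

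### Method

We replace the resolution of [FS] by a Koszul complex, as in [Gi] and [GNR]. Traces of positive affine braids on the Springer resolution have no higher cohomology (§§2–3). This principle comes from Bezrukavnikov–Mirković [BM] and Propp [Pr]; we prove the version we need in all characteristics. There are two new steps.

1. The degree zero trace of the identity is generated by matrix entries and eigenvalues (§4). The induction is inspired by extremal weight arguments [Ka] and Rickard complexes [CR].
2. The dual of our Koszul complex in rank $n$ is extracted from the trace of a positive braid in rank $4n$, taken at a fourth root of $q$ (§5).

Characteristic $2$ is excluded only to choose that fourth root.

**Conventions.** We write $D(M)$ for the bounded derived category of coherent sheaves, and functors between such categories are derived. "Generate" means generate as a thick subcategory. A complex is *connective* if it has no cohomology in positive degrees.

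## 2. Braids and projective objects

### 2.1. Notation and two known results

Let $G=GL_m$ over $k$, with Lie algebra $\mathfrak g$. Let $B$ and $\mathfrak b$ be the upper triangular matrices in $G$ and $\mathfrak g$, and $\mathfrak n$ the strictly upper triangular ones. Put
$$X=G\times^B\mathfrak b=\{(x,F_\bullet):xF_i\subset F_i\},\qquad \iota:Y=G\times^B\mathfrak n\hookrightarrow X .$$
"Equivariant" refers to $G\times\mathbb G_m$, where $\mathbb G_m$ scales $x$. We identify $B$-modules with the associated vector bundles.

Let $L_i=F_i/F_{i-1}$, and let $x_i$ be the eigenvalue of $x$ on $L_i$. For $\lambda\in\mathbb Z^m$ put $L^\lambda=\bigotimes L_i^{\lambda_i}$. The simple roots are $\alpha_i=\epsilon_{i+1}-\epsilon_i$, so $\lambda$ is dominant when $\lambda_1\le\dots\le\lambda_m$.

In every characteristic, $H^{>0}(Y,L^\lambda)=0$ for dominant $\lambda$, and $H^0(Y,\mathcal O)$ is the quotient of $k[\mathfrak g]$ by the coefficients of the characteristic polynomial ([KLT], [BK, Ch. 5]). Since $Y$ is cut out of $X$ by the regular sequence $x_1,\dots,x_m$, graded Nakayama gives
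$$H^{>0}(X,L^\lambda)=0\ \ (\lambda\text{ dominant}),\qquad H^0(X,\mathcal O)=k[\mathfrak g]\otimes_{k[x_1,\dots,x_m]^{S_m}}k[x_1,\dots,x_m].\tag{2.1}$$

For $I\subset[1,m-1]$, let $\pi_I:X\to X_I$ forget the $F_i$ with $i\in I$. Put $\Theta_I=\pi_I^*\pi_{I*}$ and $\Theta_i=\Theta_{\{i\}}$. Each $X_I$ is smooth of dimension $m^2$ with trivial canonical bundle, so $\Theta_I$ is self-adjoint. By (2.1) for the diagonal blocks, $\pi_{I*}\mathcal O$ is free. Since $\dim X\times_{\mathfrak g}X=m^2$, all fibre products $X_I\times_{X_{I''}}X_{I'}$ have the expected dimension and satisfy base change.

The extended affine braid group $\mathbb B$ is generated by $T_1,\dots,T_{m-1}$ and a lattice of elements $\theta_\lambda$. The $T_i$ satisfy the braid relations, $T_i$ commutes with $\theta_\lambda$ if $\lambda_i=\lambda_{i+1}$, and
$$\theta_\lambda=T_i\,\theta_{\lambda-\alpha_i}T_i\qquad\text{if }\lambda_{i+1}-\lambda_i=1.\tag{2.2}$$
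Each $w\in S_m\ltimes\mathbb Z^m$ has a standard lift $T_w$, and translation by a dominant $\lambda$ lifts to $\theta_\lambda$. The elements of length zero lift to the powers of
$$\omega=T_1^{-1}\cdots T_{m-1}^{-1}\theta_{\epsilon_m}=\theta_{\epsilon_1}T_1\cdots T_{m-1},\qquad \omega^m=\theta_{(1,\dots,1)} .$$
The monoid $\mathbb B^+$ of *positive braids* is generated by the $T_i$ and $\omega^{\pm1}$. It contains every $T_w$.

The scheme $X\times_{X_{\{i\}}}X$ is the union of the diagonal and a second smooth component $Z_i$. By [BR, Theorem 1.6.1], in every characteristic $\mathbb B$ acts, up to isomorphism, on $D(X)$ and $D(Y)$, compatibly with $\iota^*$. Here $\theta_\lambda$ acts by $\otimes L^\lambda$. The kernel of $T_i$ is $\mathcal O_{Z_i}$ on $X\times X$, and is the structure sheaf of $Z_i\cap(Y\times X)$ on $Y\times Y$. The kernel of $T_i^{-1}$ is an equivariant line bundle on the same scheme. (The paper [BR] uses $\mathfrak g/k$ in place of $\mathfrak g$. A linear splitting identifies $X$ and the $Z_i$ with the products of their varieties with $\mathbb A^1$. We use the relations only non-equivariantly.)

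Restriction to the two components gives the triangles
$$\mathrm{id}\to\Theta_i\to T_i,\qquad T_i^{-1}\to\Theta_i\to\mathrm{id},\tag{2.3}$$
where the last arrow is the counit; see [BM, §2.3]. The second triangle shows that $T_i\mathcal O\cong\mathcal O$. Hence $R\Gamma\circ T_i\cong R\Gamma$. By the projection formula, $T_iQ\cong Q$ whenever $Q$ is pulled back from $X_{\{i\}}$.

### 2.2. Projective objects

Let
$$\mathcal U=\{Q\in D(X):R\Gamma(bQ)\text{ is connective for all }b\in\mathbb B^+\}.$$
This class is stable under $\mathbb B^+$, extensions, summands and $[1]$. By (2.3) it is stable under each $\Theta_i$. Call $P$ *projective* if $P\in\mathcal U$ and $\operatorname{Ext}^{>0}(P,U)=0$ for all $U\in\mathcal U$.

**Lemma 2.1.**

1. *The object $\mathcal O$ is projective, and $\Theta_i$ and $\omega^{\pm1}$ preserve projectives.*
2. *The category $D(X)$ has an equivariant projective generator $E$.*
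3. *A projective in the subcategory generated by a set of projectives is a summand of a finite direct sum of them.*

*Proof.* By (2.3) there are triangles $Q\to T_i\Theta_iQ\to T_iQ$ and $T_iQ\to T_i\Theta_iQ\to T_i^2Q$. Also $T_iT_w$ equals either $T_{s_iw}$ or $T_i^2T_{s_iw}$. So the closure of $\{T_w\mathcal O\}$ under extensions and $[1]$ is stable under $\mathbb B^+$.

Every $S_m$-double coset contains a dominant translation. Thus $T_w=c\,\theta_\lambda c'$, with $\lambda$ dominant and $c,c'$ words in the $T_i^{\pm1}$. It follows that $R\Gamma(T_w\mathcal O)=R\Gamma(L^\lambda)$ is connective. Hence $\mathcal O\in\mathcal U$, and $\mathcal O$ is projective. The functors $\Theta_i$ and $\omega^{\pm1}$ preserve $\mathcal U$, and so do their adjoints. This proves (1).

The objects obtained from $\mathcal O$ by these functors are equivariant. By (2.3) they generate a $\mathbb B$-stable subcategory. It contains every $L^\lambda$, so it is $D(X)$. Finitely many of these objects suffice, because $D(X)$ has a single generator. This proves (2).

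There are no positive Ext groups between projectives. So (3) is the fact that nested silting subcategories coincide [AI, Theorem 2.18]. ∎

### 2.3. Moving a block past a line

**Lemma 2.2.** *Let $1\le a\le r<m$, and let $P=\pi_{[a,r-1]}^*Q$. For $a\le j\le r$, define $P_j$ by pulling $Q$ back to $X_{[j,r-1]}$, pushing forward to $X_{[j,r]}$, and pulling back to $X$. Put $P_{r+1}=P$. There are triangles*
$$T_j^{-1}\cdots T_r^{-1}P\to P_j\to P_{j+1}\qquad(a\le j\le r).$$
*Moreover, $T_a^{-1}\cdots T_r^{-1}P$ is pulled back from $X_{[a+1,r]}$.*

*Proof.* By base change, $P_j$ is the transform of $Q$ along
$$W_j=\{(x,F_\bullet,H):(x,F_\bullet)\in X,\ F_{j-1}\subset H\subset F_{r+1},\ \dim H=r,\ xH\subset H\}.$$
Here $W_j\to X_{[a,r-1]}$ uses $H$ in place of $F_r$. The inclusion $W_{j+1}\subset W_j$ gives a map $P_j\to P_{j+1}$; let $C_j$ be its fibre. The inclusion $W_{a+1}\subset W_a$ descends to $X_{[a+1,r]}$, so $C_a$ is pulled back from there. By (2.3), $C_r=T_r^{-1}P$. It remains to show that $C_j\cong T_j^{-1}C_{j+1}$ for $j<r$.

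Let $\pi:X\to\bar X$ forget $F_j$. The inclusion $W_{j+2}\subset W_j$ descends to $\bar W_{j+2}\subset\bar W_j$ over $\bar X$. Let $\bar C$ be the transform of $Q$ by the ideal sheaf of $\bar W_{j+2}$ in $\bar W_j$. We obtain a triangle
$$C_j\to\pi^*\bar C\to C_{j+1}.$$
By (2.3), it suffices to show that the adjoint map $\bar C\to\pi_*C_{j+1}$ is an isomorphism. This follows if, for the map $\beta:W_{j+1}\to\bar W_j$, we have
$$\mathcal I_{\bar W_{j+2}/\bar W_j}\xrightarrow{\ \sim\ }\beta_*\mathcal I_{W_{j+2}/W_{j+1}}.\tag{2.4}$$

Write $H/F_{j-1}=\ker\eta$ for a linear form $\eta$ on $F_{r+1}/F_{j-1}$, and let $t$ be the eigenvalue of $x$ on $F_{r+1}/H$. The equations are $\eta\circ(x-t)=0$. Put $N=F_{j+1}/F_{j-1}$. The $r-j$ equations coming from a local complement of $N$ are common to the four schemes in (2.4). By dimension they form a regular sequence in each case, so the projection formula lets us omit them.

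By smooth base change we may now assume $x\in\mathfrak{gl}(N)$, $t\in\mathbb A^1$ and $\eta\in N^*$. Both ideals then define the locus $\eta=0$, and we grade them by the degree $d\ge1$ in $\eta$. In degree $d$, the source of (2.4) is the degree $d$ part of $k[x,t,\eta]/(\eta\circ(x-t))$. The target is $R\Gamma(X',\mathcal O(d))$, where $X'\subset\mathfrak{gl}_2\times\mathbb A^1\times\mathbb P^1$ is cut out by the same two equations. The Koszul resolution
$$\mathcal O(d-2)\to\mathcal O(d-1)^2\to\mathcal O(d)$$
has terms without $H^1$ for $d\ge1$. This proves (2.4). ∎

**Corollary 2.3.**

1. *For an interval $I$, the functor $\Theta_I$ preserves projectives. In Lemma 2.2, if $P$ is projective then so is every $P_j$.*
2. *The functor $\omega^{-1}$ takes pullbacks from $X_{[2,r]}$ to pullbacks from $X_{[1,r-1]}$.*

*Proof.* (1) Apply Lemma 2.2 to $Q=\pi_{[a,r-1]*}Q'$. Induction on $r$ shows that $\Theta_IQ'$ is an iterated extension of objects $c^{-1}Q'$ with $c\in\mathbb B^+$. For $U\in\mathcal U$ and $b\in\mathbb B^+$, the complex
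$$R\Gamma(b\,\Theta_IU)=R\operatorname{Hom}(\Theta_Ib^{-1}\mathcal O,U)$$
is therefore an iterated extension of the connective complexes $R\Gamma(bcU)$. So $\Theta_I$ preserves $\mathcal U$. Being self-adjoint, it preserves projectives. Finally, $P_j$ is a summand of $\Theta_{[j,r]}P$, because $\pi_{[j,r-1]*}\mathcal O$ is free.

(2) We have $\omega^{-1}=T_{m-1}^{-1}\cdots T_1^{-1}\theta_{-\epsilon_1}$. The functor $\theta_{-\epsilon_1}$ preserves pullbacks from $X_{[2,r]}$. Apply the symmetry $(x,F)\mapsto(x^{\mathsf T},F^\perp)$ to the last assertion of Lemma 2.2. It shows that $T_r^{-1}\cdots T_1^{-1}$ takes these objects to pullbacks from $X_{[1,r-1]}$. By base change, the $T_i^{-1}$ with $i>r$ preserve the latter. ∎

## 3. Traces

Fix $q\in k^\times$, and let $M$ be $X$, $Y$ or $\mathfrak g$. Let $\mathrm{pr},\mathrm{ac}:G\times M\to M$ be the projection and the map $(g,z)\mapsto(g,q^{-1})\cdot z$. For a kernel $\mathcal F\in D(M\times M)$, with associated functor $\Phi_{\mathcal F}$, put
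$$\operatorname{Tr}_M(\mathcal F)=R\Gamma\bigl(G\times M,(\mathrm{pr},\mathrm{ac})^*\mathcal F\bigr),\qquad \mathsf R(M)=H^0\operatorname{Tr}_M(\mathcal O_\Delta).$$
Thus $\mathsf R(M)$ is the ring of functions on the derived fixed locus, on which $gxg^{-1}=qx$.

Let $E'$ be a generator of $D(M)$, and put $A=R\operatorname{End}(E')$. Then $E'^\vee\boxtimes E'$ generates $D(M\times M)$, and Morita theory ([BV], [Ke]) identifies $\mathcal F$ with the $A$-bimodule $R\operatorname{Hom}(E',\Phi_{\mathcal F}E')$. Hence
$$\operatorname{Tr}_M(\mathcal F)\cong R\operatorname{Hom}(E',\Phi_{\mathcal F}E')\otimes^L_{A\otimes A^{\rm op}}R\operatorname{Hom}(\mathrm{pr}^*E',\mathrm{ac}^*E').\tag{3.1}$$
If $E'$ is equivariant, the last factor is $k[G]\otimes A$ as a complex.

In particular, $\operatorname{Tr}_M(\mathcal O_\Delta)$ is the Hochschild homology of the dg category $D(M)$ with coefficients in $R\operatorname{Hom}(\mathrm{pr}^*-,\mathrm{ac}^*-)$. Every morphism $\phi:\mathrm{pr}^*Q\to\mathrm{ac}^*Q$ has a class $\operatorname{ch}(\phi)\in\mathsf R(M)$, namely its trace on the derived fixed locus. We use two standard properties of Hochschild homology.

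* The class $\operatorname{ch}$ is additive on cones.
* A Fourier–Mukai functor $\Phi:D(M)\to D(M')$ with equivariant kernel induces a map $\mathsf R(M)\to\mathsf R(M')$ taking $\operatorname{ch}(\phi)$ to $\operatorname{ch}(\Phi\phi)$.

If $E'$ is equivariant and $A$ is connective, (3.1) gives
$$\mathsf R(M)=\operatorname{Hom}(\mathrm{pr}^*E',\mathrm{ac}^*E')\big/\bigl\langle\phi\circ\mathrm{pr}^*e-\mathrm{ac}^*e\circ\phi\ :\ e\in\operatorname{End}E'\bigr\rangle.\tag{3.2}$$

**Proposition 3.1.** *The complex $\operatorname{Tr}_X(\mathcal O_\Delta)$ is connective. So is $\operatorname{Tr}_Y(\mathcal F)$, whenever $\Phi_{\mathcal F}$ is the action of a conjugate of a positive braid. Moreover, $\mathsf R(Y)=\mathsf R(X)/(x_1,\dots,x_m)$.*

*Proof.* For the first claim, take $E'=E$ in (3.1).

The object $\iota^*E$ generates $D(Y)$. For $b\in\mathbb B^+$, the complex $R\operatorname{Hom}(\iota^*E,b\,\iota^*E)$ is the Koszul complex of $x_1,\dots,x_m$ on the connective complex $R\operatorname{Hom}(E,bE)$. So it is connective. If $\Phi_{\mathcal F}=cbc^{-1}$, apply (3.1) with $E'=c\,\iota^*E$.

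Taking $b=1$ also gives $\operatorname{End}(\iota^*E)=\operatorname{End}(E)/(x_1,\dots,x_m)$. The last claim then follows from (3.2). ∎

## 4. Generation

On the fixed locus, $g$ preserves the flag. Let $t_i$ be its eigenvalue on $L_i$.

**Theorem 4.1.** *The map $k[G\times\mathfrak g][x_1,\dots,x_m,t_1,\dots,t_m]\to\mathsf R(X)$ is surjective.*

*Proof.* Let $\mathsf R'$ be the image. Call $Q\in D(X)$ *good* if $\operatorname{ch}(\phi)\in\mathsf R'$ for every $\phi:\mathrm{pr}^*Q\to\mathrm{ac}^*Q$. Sums and summands of good objects are good, and $\mathcal O$ is good by (2.1). By (3.2), it suffices to show that every projective is good.

*Step 1: braids preserve good objects.* The equivariant $K$-group of $X$ is spanned by line bundles. So $\mathsf R'$ is spanned by the classes $\operatorname{ch}(h\cdot\mathrm{can}_Q)$, where $Q$ is equivariant with structure isomorphism $\mathrm{can}_Q$, and $h\in k[G\times\mathfrak g][x_1,\dots,x_m]$. Each generator $b=T_i^{\pm1}$ or $\theta_\lambda$ takes $h\cdot\mathrm{can}_Q$ to $h'\cdot\mathrm{can}_{bQ}$, where $h'$ is obtained from $h$ by permuting the $x_j$. So its action on $\mathsf R(X)$ preserves $\mathsf R'$. Since $b$ is an equivalence, $bQ$ is good whenever $Q$ is.

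*Step 2: the induction.* Say that an object has *type $r$* if it is pulled back from $X_{[1,r-1]}$. We prove by descending induction on $r$ that projectives of type $r$ are good. The case $r=1$ is the theorem.

Objects of type $m$ are pulled back from $\mathfrak g$, so they lie in the subcategory generated by $\mathcal O$. Lemma 2.1(3) settles this case.

Let $r<m$, and assume the claim for $r+1$. Let $\mathcal G$ be the subcategory generated by the good projectives of type $r$. By Lemma 2.1(3), it suffices to show that $\mathcal G$ contains all objects of type $r$.

*Step 3: a symmetry of $\mathcal G$.* Put $b=T_1^{-1}\cdots T_r^{-1}$. We claim that $\omega^{-1}b$ preserves $\mathcal G$. Let $P$ be a good projective of type $r$. Lemma 2.2 and Corollary 2.3 give a triangle
$$bP\to P_1\to P_2,$$
where $P_1$ and $P_2$ are projectives pulled back from $X_{[2,r]}$. The object $bP$ is good by Step 1. The object $P_1$ has type $r+1$, so it is good by induction.

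We show that $P_2$ is good. The obstruction to lifting $\phi:\mathrm{pr}^*P_2\to\mathrm{ac}^*P_2$ to $P_1$ lies in
$$\operatorname{Ext}^1(\mathrm{pr}^*P_1,\mathrm{ac}^*bP)\cong\operatorname{Ext}^1(\mathrm{pr}^*P_1,\mathrm{ac}^*P).$$
Here we used $b^{-1}P_1\cong P_1$, which holds because $P_1$ is pulled back from $X_{[1,r]}$. This group vanishes, since $P_1$ and $P$ are summands of sums of copies of the equivariant projective $E$. So $\phi$ lifts to a morphism $\phi_1$ on $P_1$, which induces $\phi_0$ on $bP$. Then
$$\operatorname{ch}(\phi)=\operatorname{ch}(\phi_1)-\operatorname{ch}(\phi_0)\in\mathsf R'.$$

By Step 1 and Corollary 2.3(2), $\omega^{-1}P_1$ and $\omega^{-1}P_2$ are good projectives of type $r$. Hence $\omega^{-1}bP\in\mathcal G$, as claimed.

*Step 4: conclusion.* The inverse of $\omega^{-1}b$ is $T_{r+1}^{-1}\cdots T_{m-1}^{-1}\theta_{\epsilon_m}$, which is the element $\omega$ for the last $m-r$ strands. So $(\omega^{-1}b)^{m-r}$ is the tensor product with $(L_{r+1}\cdots L_m)^{-1}\cong\det F_r$, and this operation preserves $\mathcal G$.

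By induction $\mathcal G$ contains $\Theta_{[1,r]}E$, and therefore every object of type $r+1$. It thus contains all nonnegative powers of $\bigotimes_{i\ge r}\det F_i$. The inverse of this line bundle is ample on $X_{[1,r-1]}$, so these powers generate $D(X_{[1,r-1]})$. Hence $\mathcal G$ contains every object of type $r$. ∎

## 5. Vanishing

### 5.1. Koszul complexes

Write $\operatorname{Kos}_S(\mathcal E,\psi)$ for the Koszul complex, in degrees $\le0$, of a section $\psi$ of a vector bundle $\mathcal E$ on $S$. We use the following reduction repeatedly. Suppose $\mathcal E'\subset\mathcal E$ is a subbundle, and the image of $\psi$ in $\mathcal E/\mathcal E'$ is a regular section with zero scheme $Z$. Then
$$\operatorname{Kos}_S(\mathcal E,\psi)\xrightarrow{\ \sim\ }\operatorname{Kos}_Z(\mathcal E',\psi).\tag{5.1}$$

On $G\times^B(B\times\mathfrak n)$, with points $(g,x)$, put $u_i=x_{i,i+1}$ and $\delta_i=t_i-qt_{i+1}$. Then $u_i$ is a section of $L^{-\alpha_i}$, and
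$$(gx-qxg)_{i,i+1}=u_i\delta_i .$$
Let $\mathfrak n_I\subset\mathfrak n$ be defined by $u_i=0$ for $i\in I$. For disjoint $I,J\subset[1,m-1]$, put
$$\mathcal K_{I,J}=\operatorname{Kos}_{S_{I,J}}(\mathfrak n_{I\cup J},\,gx-qxg),\qquad S_{I,J}=\{u_i=0\ (i\in I),\ \delta_j=0\ (j\in J)\}.$$
For $i\notin I\cup J$, (5.1) reduces $\mathcal K_{I,J}$ to the divisor $u_i\delta_i=0$. Restricting to its two components gives triangles
$$\mathcal K_{I\cup i,J}\xrightarrow{\delta_i}\mathcal K_{I,J}\to\mathcal K_{I,J\cup i},\tag{5.2}$$
$$\mathcal K_{I,J\cup i}\otimes L^{\alpha_i}\xrightarrow{u_i}\mathcal K_{I,J}\to\mathcal K_{I\cup i,J}.\tag{5.3}$$

**Lemma 5.1.** *Suppose that $J$ contains no two consecutive integers and that $\lambda_{j+1}-\lambda_j=1$ for all $j\in J$. Put $T_J=\prod_{j\in J}T_j$. Then $T_J^{-1}\theta_\lambda$ has a kernel $\mathcal F$ on $Y\times Y$ with*
$$\operatorname{Tr}_Y(\mathcal F)\cong R\Gamma(\mathcal K_{\emptyset,J}\otimes L^\lambda).$$
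*In particular, $\operatorname{Tr}_Y(\mathcal O_\Delta)=R\Gamma(\mathcal K_{\emptyset,\emptyset})$.*

*Proof.* Put $\mu=\lambda-\sum_{j\in J}\alpha_j$. By (2.2), $T_J^{-1}\theta_\lambda=\theta_\mu T_J$.

Consider triples $(x,F,F')$ with $(x,F)\in Y$ and $F_i=F_i'$ for $i\notin J$. Let $\gamma_j:L'_j\to L_{j+1}$ be the natural map. The kernel of $T_J$ is the structure sheaf of the subscheme $\{u_j\gamma_j=0,\ j\in J\}$. Indeed, if $L_j'=[v_1:v_2]$, then $Z_j$ has equation $(x_j-x_{j+1})v_1+u_jv_2=0$, and different $j$ involve disjoint diagonal blocks.

Let $G_J\supset B$ be the parabolic subgroup with these blocks. The map $(g,F)\mapsto(F,gF)$ is smooth. So the trace is the cohomology of $\operatorname{Kos}(\mathfrak n,\psi)\otimes L^\mu$ on
$$G\times^B\{(g,x)\in G_J\times\mathfrak n:\ u_j\gamma_j=0\ (j\in J)\},\qquad \gamma_j=g_{j+1,j},\quad\psi=x-qg^{-1}xg .$$

We replace the equations $u_j\gamma_j=0$ by $\gamma_j=\delta_j=0$, one at a time. Suppose this has been done for $J'\subset J$. We then have a scheme $S$, the bundle $\mathcal E=\mathfrak n_{J'}$, and the twist by the weight $\mu+\sum_{i\in J'}\alpha_i$. Take $j\in J\setminus J'$, and put $\mathcal E'=\mathfrak n_{J'\cup j}$. Write $S=D\cup\Gamma$, with $D=\{u_j=0\}$ and $\Gamma=\{\gamma_j=0\}$. On $D$ the section $\psi$ lies in $\mathcal E'$, so there is a square of surjections
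$$\begin{array}{ccc}\operatorname{Kos}_S(\mathcal E,\psi)&\to&\operatorname{Kos}_D(\mathcal E',\psi)\\ \downarrow&&\downarrow\\ \operatorname{Kos}_\Gamma(\mathcal E,\psi)&\to&\operatorname{Kos}_{D\cap\Gamma}(\mathcal E',\psi).\end{array}$$

Let $C$ and $C'$ be the kernels of the top and bottom rows. The ideal of $\Gamma$ in $S$ is $\mathcal O_D\otimes L^{-\alpha_j}$, and $(\mathcal E/\mathcal E')^*=L^{\alpha_j}$. Hence $C\to C'$ is surjective, and the terms of its kernel are exterior powers of $\mathcal E'^*|_D$. So are the terms of $\operatorname{Kos}_D(\mathcal E',\psi)$.

Forgetting $F_j$ makes $D$ a $\mathbb P^1$-bundle. The bundle $\mathcal E'$ is trivial on the fibres, and the twist has degree $-1$ on them. All these terms are therefore acyclic after twisting. So $\operatorname{Kos}_S(\mathcal E,\psi)$, $C$ and $C'$ have the same twisted cohomology. As in (5.3),
$$C'\simeq\operatorname{Kos}_{\Gamma\cap\{\delta_j=0\}}(\mathcal E',\psi)\otimes L^{\alpha_j},$$
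which completes the step.

At the end $g\in B$, and left multiplication by $g$ turns $\psi$ into $gx-qxg$. ∎

**Lemma 5.2.** *Let $m=2d$, $J=\{2,4,\dots,m-2\}$ and $\lambda=(0;\,0,1;\,0,1;\dots;0,1;\,1)$. Then $T_J^{-1}\theta_\lambda$ is conjugate to a positive braid.*

*Proof.* Let $\nu=(0^d,1^d)$, and let $z$ be the shortest permutation with $z\nu=\lambda$. Its length is $\binom{d-1}2$. By (2.2), $\theta_\nu=T_{z^{-1}}\theta_\lambda T_z$.

The permutation $w=z^{-1}\bigl(\prod_{j\in J}s_j\bigr)z$ interchanges the blocks $[2,d]$ and $[d+1,2d-1]$. Its length is $(d-1)^2=2\binom{d-1}2+|J|$. So $T_w=T_{z^{-1}}T_JT_z$, and
$$T_z^{-1}(T_J^{-1}\theta_\lambda)T_z=T_w^{-1}\theta_\nu=T_w^{-1}T_v\,\omega^d,$$
where $v$ interchanges $[1,d]$ and $[d+1,2d]$. Both $v$ and $w$ are involutions, and every inversion of $w$ is an inversion of $v$. Hence $T_w^{-1}T_v=T_{w^{-1}v}$ is positive. ∎

### 5.2. From rank $4n$ to rank $n$

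From now on $G=GL_n$ and $\Pi=[1,n-1]$. Put $\mathcal L=L_1^{-1}\otimes L_n$.

**Proposition 5.3.** *Suppose $\operatorname{char}k\neq2$. There is an affine open subset $G^\circ\subset G$, containing every element with eigenvalues in $q^{\mathbb Z}$, over which the following hold.*

1. *Each $R\Gamma(\mathcal K_{I,J})$ is connective, and its $H^0$ is a quotient of $k[G^\circ\times\mathfrak g][t_1,\dots,t_n]$.*
2. *$H^0(\mathcal K_{\emptyset,\Pi})=\mathsf R(Y)/(\delta_1,\dots,\delta_{n-1})$.*
3. *$R\Gamma(\mathcal K_{\emptyset,\Pi}\otimes\mathcal L)$ is connective.*

*Proof.* Choose $\zeta$ with $\zeta^4=q$ such that $1,\zeta,\zeta^2,\zeta^3$ are distinct modulo $q^{\mathbb Z}$. If $q$ has infinite order, any fourth root works. If $q$ has order $e$, take a fourth root of order $4e$. This is possible because $\operatorname{char}k\ne2$.

Write $\mathbf K_{I,J}$ for the complexes of §5.1 for the group $\mathbf G=GL_{4n}$ and the parameter $\zeta$, with variables $(h,\xi)$. Let $\mathbf J$ and $\lambda$ be as in Lemma 5.2, with $m=4n$. Proposition 3.1, Theorem 4.1 and Lemmas 5.1 and 5.2 give two facts.

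* **(a)** $R\Gamma(\mathbf K_{\emptyset,\emptyset})$ is connective. Its $H^0$ is generated by functions of $(h,\xi)$ and the eigenvalues of $h$.
* **(b)** $R\Gamma(\mathbf K_{\emptyset,\mathbf J}\otimes L^\lambda)$ is connective.

These properties survive derived base change and passage to an open and closed part. We apply these operations in three stages.

*Restrict $h$.* Write $k^{4n}=\bigoplus_{a\in\mathbb Z/4}V_a$, with $V_a=k^n$. Let $\mathbf H^\circ\subset\prod GL(V_a)$ be the affine open set on which

* $\operatorname{Ad}h-1$ is invertible on $\operatorname{Hom}(V_a,V_b)$ for $b\ne a$, and
* $\operatorname{Ad}h-\zeta$ is invertible on $\operatorname{Hom}(V_a,V_b)$ for $b\ne a+1$.

The conjugation map $\mathbf G\times\mathbf H^\circ\to\mathbf G$ is smooth and our complexes are $\mathbf G$-equivariant. So their derived restriction to $\mathbf H^\circ$ is the ordinary one.

The projections onto the $V_a$ are polynomials in $h$, so $h$-stable flags are graded. The space therefore splits into open and closed parts, indexed by the word listing the degrees of $L_1,\dots,L_{4n}$. By (5.1) and the second condition on $\mathbf H^\circ$, we may eliminate all components of $\xi$ except the maps $\xi_a:V_a\to V_{a+1}$.

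*Choose a word.* Take the word $(3,2,1,0)$ repeated $n$ times. A graded flag is then a complete flag $F^a_\bullet$ in each $V_a$, and the conditions on $\xi$ are
$$\xi_aF_i^a\subset F_i^{a+1}\quad(a=0,1,2),\qquad \xi_3F_i^3\subset F^0_{i-1}.$$
In case (a), given $I\subset\Pi$, we also interchange the letters in positions $4i$ and $4i+1$ for each $i\in I$. The only effect is to add the conditions $\xi_3F^3_{i+1}\subset F^0_{i-1}$ for $i\in I$.

*Invert $\xi_0,\xi_1,\xi_2$.* Use these three maps to identify the $V_a$. This splits off a factor $G^3$ and identifies the four flags. The remaining map $x=\xi_3\xi_2\xi_1\xi_0$ lies in $\mathfrak n_I$. The equations become
$$h_{a+1}-\zeta h_a=0\ \text{ in }\mathfrak b\quad(a=0,1,2),\qquad h_0x-\zeta xh_3=0\ \text{ in }\mathfrak n_I .$$
The first three form a regular sequence and give $h_a=\zeta^ag$, where $g=h_0$. The last becomes $gx-qxg=0$. Put
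$$G^\circ=\{g:(g,\zeta g,\zeta^2g,\zeta^3g)\in\mathbf H^\circ\}.$$
By the choice of $\zeta$, this set contains every $g$ with eigenvalues in $q^{\mathbb Z}$. In case (a) we have obtained $\mathcal K_{I,\emptyset}\boxtimes\mathcal O_{G^3}$ over $G^\circ$. This proves (1) for $J=\emptyset$.

In case (b) we have $I=\emptyset$. The indices $4i-2\in\mathbf J$ impose the diagonal entries of $h_2-\zeta h_1=0$ on the ambient space instead of through the Koszul complex. By (5.1) this changes nothing. The indices $4i\in\mathbf J$ impose $t_i=qt_{i+1}$ and replace the bundle $\mathfrak n$ by $\mathfrak n_\Pi$ in the last equation. So we obtain $\mathcal K_{\emptyset,\Pi}$. For $n\geq2$, summing $\lambda$ in consecutive groups of four gives $(1,2,\dots,2,3)$. Hence $L^\lambda$ becomes $\mathcal L$; for $n=1$ both are trivial. This proves (3).

Finally, induct on $|J|$ using (5.2). The first map there is linear over $k[G^\circ\times\mathfrak g][t_1,\dots,t_n]$ and takes $1$ to $\delta_i$. So $R\Gamma(\mathcal K_{I,J\cup i})$ is connective, with $H^0=H^0(\mathcal K_{I,J})/(\delta_i)$. This proves (1) and (2). ∎

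## 6. Proofs of the main theorems

We use the following observation. If a connective coherent complex on a variety has support of dimension at most $d$, its Grothendieck dual lies in degrees $\ge-d$. Applying this twice gives:

> **(∗)** Suppose $C$ and $C'$ are connective, have support of dimension at most $d$, and the dual of $C$ is $C'[d]$. Then both are sheaves, Cohen–Macaulay of pure dimension $d$.

### Proof of Theorem A

Let $g_0=\operatorname{diag}(q^{n-1},\dots,q,1)$, and put
$$S=G\times^B\bigl((g_0+\mathfrak n)\times\mathfrak n\bigr),\qquad \mathcal Z_f=\operatorname{Kos}_S\bigl(\mathfrak n_\Pi,\ gx-f(x)g\bigr).$$
Let $C_f$ and $C_f'$ be the direct images of $\mathcal Z_f$ and $\mathcal Z_f\otimes\mathcal L$ on $G\times\mathfrak g$. Their formation commutes with derived base change in $\Lambda$. In Steps 1–3, $\Lambda=k$ is algebraically closed.

*Step 1: both complexes are connective, and $k[G\times\mathfrak g]\to H^0(C_f)$ is surjective.* For $f=qT$, this is Proposition 5.3 with $t_n=1$.

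In general, consider the family $f_s(T)=f(sT)/s$ over $\mathbb A^1$. In $G\times\mathfrak g\times\mathbb A^1$, let $\mathcal T$ be the closed set where $C'_{f_s}\oplus\operatorname{Cone}(\mathcal O\to C_{f_s})[-1]$ has cohomology in positive degree. By Nakayama's lemma, $\mathcal T$ does not meet $s=0$. It lies in the image of $S\times\mathbb A^1$. It is stable under conjugation and under $(x,s)\mapsto(cx,s/c)$.

Suppose $(g,x,s)\in\mathcal T$. Conjugating into $S$ and taking a limit under a regular cocharacter gives $(g_0,0,s)\in\mathcal T$. Scaling then gives $(g_0,0,0)\in\mathcal T$, a contradiction. So $\mathcal T$ is empty.

*Step 2: the support.* Fix a nilpotent $x$ with $l$ Jordan blocks. The solutions of $gxg^{-1}=f(x)$ form a coset of the centralizer $Z(x)$. They act on the spaces
$$N_i=(\ker x^i+\operatorname{im}x)/(\ker x^{i-1}+\operatorname{im}x).$$
We have $\sum\dim N_i=l$, and $Z(x)\to\prod GL(N_i)$ is surjective. On the support of $C_f$ and $C_f'$, the eigenvalues of $g$ lie in a finite set, and this imposes $l$ conditions. So the part of the support over the orbit of $x$ has dimension at most $n^2-l$.

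If $x\in\mathfrak n$ is regular, it determines the flag, and $[\mathfrak n,x]=\mathfrak n_\Pi$. The map $g\mapsto gxg^{-1}$ from $g_0+\mathfrak n$ to $qx+\mathfrak n_\Pi$ is then smooth and surjective, and its fibres are cosets of $1+xk[x]$. Thus over the regular locus, $C_f$ is the structure sheaf of the smooth irreducible variety, of dimension $n^2-1$, whose closure is $\mathfrak X_f$.

*Step 3: duality.* The variety $S$ has canonical bundle $(\det\mathfrak n)^{-1}$. Moreover
$$\dim S-\operatorname{rk}\mathfrak n_\Pi=n^2-1,\qquad \det\mathfrak n_\Pi\otimes(\det\mathfrak n)^{-1}=\mathcal L .$$
So the Grothendieck dual of $C_f$ is $C'_f[n^2-1]$. By (∗) and Step 1, $C_f$ is a Cohen–Macaulay quotient ring of $k[G\times\mathfrak g]$, of pure dimension $n^2-1$. By Step 2 it is irreducible and generically reduced. It is therefore a domain, equal to $k[\mathfrak X_f]$.

*Step 4: general $\Lambda$.* The case of a field follows by flat base change. Over a discrete valuation ring, both derived fibres of $C_f$ lie in degree $0$. For $i\ne0$, the finitely generated module $H^i(C_f)$ is then killed by a power of the uniformizer and is divisible by it, so it vanishes. It follows also that $H^0(C_f)$ is torsion-free.

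The cokernel of $\Lambda[G\times\mathfrak g]\to H^0(C_f)$ vanishes on both fibres, so it is zero. Hence $H^0(C_f)$ defines a flat closed subscheme with geometrically integral Cohen–Macaulay fibres. This subscheme is Cohen–Macaulay and is the closure of its generic fibre, so it is $\mathfrak X_f$. ∎

### Proof of Corollary B

On the generic fibre, $g$ is conjugate to the regular semisimple element $g_0$, and $\log(1+x)$ ranges over the $q$-eigenspace of $\operatorname{Ad}g$. So the generic fibre is a vector bundle over a conjugacy class, and is smooth. The special fibre is reduced by Theorem A. Thus $\mathfrak X_f$ is regular in codimension one. Being Cohen–Macaulay, it is normal. By excellence, all the stated properties pass to the completed local rings. ∎

### Proof of Theorem D

Take $q=1$ and $m=n$. Let $\mathcal K=\operatorname{Kos}(\mathfrak n,[y,x])$ on $G\times^B(\mathfrak b\times\mathfrak b)$. Over the open set where $g=1+y$ is invertible, the computation at the start of Lemma 5.1 gives
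$$\operatorname{Tr}_X(\mathcal O_\Delta)=R\Gamma\operatorname{Kos}(\mathfrak b,[y,x]).$$
The complex $\operatorname{Kos}(\mathfrak b,[y,x])$ has a filtration with quotients $\mathcal K\otimes\bigwedge^i(\mathfrak b/\mathfrak n)^*[i]$ for $i\ge0$, and $\mathfrak b/\mathfrak n$ is a trivial bundle. So its top nonzero hypercohomology agrees with that of $\mathcal K$.

By Proposition 3.1 and Theorem 4.1, over this open set $R\Gamma(\mathcal K)$ is connective, and its $H^0$ is generated by matrix entries and joint eigenvalues. By homogeneity in $y$, both statements hold over all of $\mathfrak g^2$.

The commuting pairs in which $x$ has exactly $d$ distinct eigenvalues form a set of dimension $n^2+d$, since there are finitely many conjugacy classes with a given spectrum. The Grothendieck dual of $R\Gamma(\mathcal K)$ is $R\Gamma(\mathcal K)[n^2+n]$. By (∗), $H^0(\mathcal K)$ is a Gorenstein quotient of $k[\mathfrak g^2\times(\mathbb A^2)^n]$, of pure dimension $n^2+n$.

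Where $x$ is regular, $\operatorname{ad}x:\mathfrak b\to\mathfrak n$ is surjective and $x$ has finitely many stable flags. There $\operatorname{Spec}H^0(\mathcal K)$ is a vector bundle over an open subset of $X$, so it is smooth. The same holds where $y$ is regular.

The remaining locus has codimension at least two. Indeed, a non-regular $x$ with $d\ge n-1$ is semisimple, and a general element of its centralizer is regular. So $H^0(\mathcal K)$ is normal. Its spectrum is therefore the reduced variety $\mathcal I_n$. ∎

### Proof of Theorem C

Take $f=T$ and $y=g-1$. Commuting nilpotent matrices can be simultaneously triangularized. So every point of $\mathcal C_n^{\rm nil}$ is in the image of the zero scheme of $\mathcal Z_f$, and hence lies in $\operatorname{Spec}H^0(C_f)=\mathfrak X_f$. Thus $\mathcal C_n^{\rm nil}=\mathfrak X_f$, which is Cohen–Macaulay by Theorem A.

Now assume $n!\neq0$ and $n\geq 2$. Put $y_i=t_i-1$. Propositions 3.1 and 5.3(2) give
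$$k[\mathcal C_n^{\rm nil}]=\mathsf R(X)/(x_1,y_1,\dots,x_n,y_n).\tag{6.1}$$

The ring $\mathsf R(\mathfrak g)=k[G\times\mathfrak g]/(xy-yx)$ is reduced. This is a theorem of [SY], and it also follows from the above. Pushforward along $X\to\mathfrak g$ induces a map $\mathsf R(X)\to\mathsf R(\mathfrak g)$. By (2.1), its composite with pullback is multiplication by $n!$. So $\mathsf R(\mathfrak g)$ embeds in $\mathsf R(X)$, which is reduced by the proof of Theorem D.

Suppose $h\in\mathsf R(\mathfrak g)$ vanishes on $\mathcal C_n^{\rm nil}$. By (6.1) and Theorem 4.1, we can write $h=\sum h_j\varphi_j$ in $\mathsf R(X)$. Here $h_j\in\mathsf R(\mathfrak g)$, and each $\varphi_j$ is a polynomial in the $x_i,y_i$ without constant term.

Every ordering of the joint eigenvalues of a commuting pair comes from a stable flag. Averaging over $S_n$ therefore gives $h=\sum h_j\bar\varphi_j$ at every point, with each $\bar\varphi_j$ symmetric. Since $n!\ne0$, each $\bar\varphi_j$ is a polynomial without constant term in the power sums $\sum_ix_i^ay_i^b=\operatorname{tr}(x^ay^b)$, $a+b\geq1$; see [Ry]. As $\mathsf R(\mathfrak g)$ is reduced, $h$ lies in the ideal generated by these traces.

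Finally, $\det(1+y)\equiv1$ modulo the traces, so inverting it did not change the quotient. ∎
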